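\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hC}{\widehat{C}}
\newcommand{\hg}{\widehat{\gamma}}
\newcommand{\head}[1]{\medskip\noindent\textit{#1}\quad}

\title{Phylogenetic reconstruction with indels:\\ Optimal sequence length and a phase transition}
\author{Claude}
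\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the reconstruction of a phylogeny on $n$ taxa from unaligned sequences. Under a molecular clock and below the Kesten--Stigum bound, we give an efficient algorithm for which sequences of length $O(\log^2 n)$ suffice. When the insertion and deletion rates are equal and positive, we show that this order is necessary, and that polynomial length is necessary above the bound. We also treat trees without a clock, and answer a question of Daskalakis and Roch on trees of linear diameter. The main tool is a hypercontractive inequality for the indel process.
\end{abstract}

\section{Introduction}

We determine the order of the number of sites needed to reconstruct a clock-like phylogeny when insertions and deletions (\emph{indels}) occur at the same constant rate.

\head{Phylogenetic background.}
A phylogeny is a tree whose leaves are present-day species. A sequence drawn at the root mutates along the branches, and the problem is to recover the tree from the sequences at the $n$ leaves. Most of the theory allows substitutions only, so that sites in the same position have a common origin. Indels, as modeled for instance in \cite{TKF}, destroy this correspondence, and the data do not say how to restore it.

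\head{Sequence-length requirements.}
The \emph{sequence-length requirement} is the length needed for reconstruction with high probability. It is well understood for the symmetric two-state model without indels. Polynomial length suffices whenever branch lengths are bounded between constants \cite{ESSW}. Below the \emph{Kesten--Stigum bound} $g^*=\ln\sqrt2$ on branch lengths the requirement drops to $\Theta(\log n)$, while above it polynomial length is necessary \cite{Mossel,DMRa,MHR}.

Daskalakis and Roch \cite{DR} gave the first guarantee with indels: polynomial length suffices on ultrametric trees with constant indel rates. They asked whether this holds for all trees with bounded branch lengths. Andoni, Braverman and Hassidim \cite{ABH} obtained polylogarithmic length for indel probabilities $O(1/\log^2 n)$. The strongest earlier result known to us is due to Ganesh and Zhang \cite{GZ}, who work in a discrete-time variant of the model. They show that $\log^\kappa n$ sites suffice below $g^*$, for a sufficiently large constant $\kappa$, with constant indel probabilities. They assume discretized branch lengths, polylogarithmic depth, and nearly equal insertion and deletion probabilities. The lower bounds they compare with come from the model without indels.

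\head{A new approach.}
The algorithms of \cite{DR,GZ} compare sums of letters over long blocks. For a failure probability of $n^{-\beta}$ one wants order $\log n$ blocks. With $\log^2 n$ sites, a block then has order $\log n$ sites, and two difficulties appear. First, the displacement of a site between an ancestor and a leaf is typically of order $\log^{3/2}n$, which is many blocks. We undo this blur by a deconvolution. Second, a few branches near the ancestor can have unusually large displacements, which do not average out. We handle these by searching over polynomially many coarse alignments.

\head{Related work.}
We use several earlier ideas. Block sums, and the analysis of displacements through a branching process, are from \cite{DR}. Weighted averages of leaves as ancestral estimates are studied in \cite{MP}. Roch \cite{Roch} used them for distance estimation, descending $\log\log n$ levels to gain independence, and \cite{GZ} combined this with block sums. Peres and Roch \cite{PR} proved exponential moment bounds for such averages without indels. Aligning by block correlations is familiar from trace reconstruction \cite{HPPZ}. Our hypercontractive inequality is proved by the semigroup method of Gross \cite{Gross}. The lower bound above $g^*$ follows the plan of Mossel \cite{Mossel}, and uses the fact that sequence lengths alone say little, as observed in a related setting in \cite{FLR}. For ancestral reconstruction with rare indels, see \cite{ADHR}.

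\subsection{Model of sequence evolution}

We use the two-state model of \cite{DR}. The phylogeny $T$ is a rooted binary tree with $n$ labeled leaves. Each edge $e$ has a duration $t_e$ and nonnegative rates $\eta_e,\mu_e,\lambda_e$.

\begin{definition}[Evolutionary process]
The root carries $k$ independent uniform letters in $\{\pm1\}$. Along an edge $e$, independently of everything else, each site changes sign at rate $\eta_e$, is deleted at rate $\mu_e$, and inserts a new site immediately to its right at rate $\lambda_e$. The \emph{left end} of the sequence also inserts a new first site at rate $\lambda_e$. New letters are uniform. An inserted site counts as a descendant of whatever inserted it.
\end{definition}

\begin{definition}[Branch lengths and molecular clock]
The \emph{length} of $e$ is
\[
\tau_e=\Bigl(2\eta_e+\frac{\lambda_e+\mu_e}{2}\Bigr)t_e .
\]
We write $\tau(\cdot,\cdot)$ for the resulting metric and $H$ for the largest distance from the root to a leaf. The \emph{molecular clock} holds if the three rates do not depend on the edge and all leaves are at distance $H$ from the root.
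\end{definition}

Let $K_v$ be the length of the sequence at $v$. The expected number of descendants at $v$ of the root sites is $k_v=k\exp\bigl(\sum_e(\lambda_e-\mu_e)t_e\bigr)$, where the sum is over the edges above $v$. Put $k_*=\min_vk_v$. If $\lambda_e\ge\mu_e$ for all $e$, then $k_*=k$. To \emph{reconstruct} $T$ is to return its unrooted topology. Polynomial time refers to the size of the input.

\subsection{Main results}

\head{Statement of results.}
Our main theorem is set in the same model as that of \cite{DR}.

\begin{theorem}[Main result: molecular clock]\label{thm:main}
For all $0<f\le g<g^*$ and $\beta>0$ there are a constant $C$ and a polynomial-time algorithm with the following property. If the molecular clock holds, $f\le\tau_e\le g$ for all $e$, and
\[
k_*\ge C\log^2n,
\]
then the algorithm reconstructs $T$ with probability at least $1-n^{-\beta}$.
\end{theorem}

The algorithm is not given the rates, and branch lengths are not discretized. Neither the exponent $2$ nor the bound $g^*$ can be improved.

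\begin{theorem}[Lower bounds]\label{thm:lower}
Fix $\eta\ge0$, $\lambda=\mu>0$ and $t>0$, and give these parameters to every edge of the complete binary tree. Let $\tau$ be the common branch length. There is $c>0$ such that, for large $n$, every procedure fails with probability at least $c$ on some labeling of the leaves, provided that either
\begin{enumerate}
\item[(a)] $k\le c\log^2n$, or
\item[(b)] $\tau>g^*$ and $k\le n^c$.
\end{enumerate}
\end{theorem}

Thus, for every fixed $\lambda=\mu>0$, the requirement is $\Theta(\log^2n)$ below $g^*$ and $n^{\Theta(1)}$ above it. In particular, the $O(\log n)$ bound of the substitution model does not survive the introduction of indels.

\head{Extensions.}
The next two theorems need no clock and allow any depth. The first has the symmetry and discretization assumptions of \cite[Theorem~1]{GZ}.

\begin{theorem}[General trees below the bound]\label{thm:sym}
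Fix $0<\Delta\le g<g^*$ and $\beta>0$. Suppose that $\lambda_e=\mu_e$ and $\tau_e\in\Delta\Z\cap[\Delta,g]$ for all $e$. There are a constant $C$ and a polynomial-time algorithm that reconstructs $T$ with probability at least $1-n^{-\beta}$ if either
\begin{enumerate}
\item[(a)] $k\ge C(H+\log^2n)\log n$, or
\item[(b)] $k\ge CH\log n$, and $\lambda_et_e/\tau_e$ is a constant known to the algorithm.
\end{enumerate}
\end{theorem}

Order $H\log n$ is necessary for $\beta\ge2$ (Remark~\ref{rem:height}). So (b) is optimal at every height, and (a) is optimal when $H\ge\log^2n$. The last theorem answers the question in \cite{DR}.

\begin{theorem}[General trees, arbitrary rates]\label{thm:poly}
For all $0<f\le g<\infty$ and $\beta>0$ there are a constant $C$ and a polynomial-time algorithm that reconstructs $T$ with probability at least $1-n^{-\beta}$ whenever $f\le\tau_e\le g$ for all $e$ and $k_*\ge n^C$.
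\end{theorem}

\head{Proof sketch.}
The proof of Theorem~\ref{thm:main} has four steps.
\begin{enumerate}
\item[(1)] \textit{Expectations.} Linear statistics of a sequence evolve by a heat equation. Inverting it at low frequencies gives nearly unbiased estimates of ancestral block sums.
\item[(2)] \textit{Hypercontractivity.} The indel process smooths all functions at the rate suggested by the linear ones. Below $g^*$, this makes the noise from more than $\log_2\log n+O(1)$ levels down negligible.
\item[(3)] \textit{Alignment.} The displacements in the remaining top levels can be described well enough with $O(\log n)$ bits. We maximize a correlation over all such descriptions.
\item[(4)] \textit{Concentration.} For each description, the correlation is concentrated around a weighted count of shared sites. A union bound finishes the argument.
\end{enumerate}

\head{Organization.}
Section~\ref{sec:channel} studies a single path. Section~\ref{sec:distance} defines and analyzes the distance estimator, and Section~\ref{sec:together} proves Theorem~\ref{thm:main}. Lower bounds are in Section~\ref{sec:lower} and extensions in Section~\ref{sec:ext}.

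\section{The indel channel}\label{sec:channel}

Rescale time on each edge so that $t_e=\tau_e$. Then $\lambda_e+\mu_e+4\eta_e=2$. We regard $T$ as a metric tree, with a sequence at each point. Instead of changing sign at rate $\eta$, a site is equivalently \emph{refreshed} with a uniform letter at rate $2\eta$.

Extend the root sequence to the right by infinitely many independent uniform letters. Each point $z$ then carries a uniform infinite sequence $\sigma_z=(\sigma_z(a))_{a\ge0}$, of which the real sequence is the prefix of length $K_z$. For $b\in\ell^2$ we write $\ip{b}{\sigma_z}=\sum_ab(a)\sigma_z(a)$.

A \emph{scale} is a function $\Lambda(z)$ proportional to $k_z$. Its minimum is denoted $\Lambda_*$. For a downward path of length $t$ from $z$ to $z'$, define
\[
M=\frac{\Lambda(z')}{\Lambda(z)},\qquad
\nu=\Lambda(z')\int\frac{\lambda}{\Lambda},\qquad
\gamma(z,z')=\int\frac{\mu}{\Lambda}\le\frac{2t}{\Lambda_*},
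\]
with integrals along the path. Note that $\Lambda(z')\gamma(z,z')=1+\nu-M$. A site of $z$ reaches $z'$ \emph{intact}, that is, neither deleted nor refreshed, with probability
\begin{equation}\label{eq:intact}
e^{-\int(2\eta+\mu)}=e^{-t}\sqrt M .
\end{equation}

\subsection{Site counts}

\begin{lemma}[Single channel: number of descendants]\label{lem:count}
Let $X$ be the number of sites at $z'$ descended from $a$ given sites of $z$ and from the left end. Then
\begin{equation}\label{eq:pgf}
\E(1-\kappa)^X=\frac1{1+\nu\kappa}\Bigl(1-\frac{M\kappa}{1+\nu\kappa}\Bigr)^a .
\end{equation}
In particular $\E X=aM+\nu$ and $\Var X=aM(1+2\nu-M)+\nu(1+\nu)$. With $\bar X=X/\Lambda(z')$ and $v=(1+2t)/\Lambda_*$,
\begin{equation}\label{eq:bern}
\log\E e^{s(\bar X-\E\bar X)}\le Cvs^2\,\E\bar X\qquad\text{for }|s|\le1/(4v).
\end{equation}
If the left end is omitted, so is the first factor in \eqref{eq:pgf}, and \eqref{eq:bern} still holds.
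\end{lemma}

\begin{proof}
On one edge, \eqref{eq:pgf} is the classical formula for a linear birth--death process \cite{Kendall}, with immigration at rate $\lambda$. Its form is preserved by composition. Put $x=e^s-1$. Using $\log(1+y)\le y$ on each factor, we get, for $|s|\le1/(4+4\nu)$,
\[
\log\E e^{sX}\le\frac{x\,\E X}{1-\nu x}\le\bigl(s+C(1+\nu)s^2\bigr)\E X .
\]
Since $(1+\nu)/\Lambda(z')\le v$, rescaling gives \eqref{eq:bern}.
\end{proof}

\subsection{Linear statistics}

Let $\cL\phi=-(y\phi')'$ on $L^2(\R_+)$. We define it as the nonnegative self-adjoint operator given by minus the Laplacian on radial functions of $x\in\R^2$, with $y=|x|^2/4$. We pass from functions to coefficient vectors by Poissonization:
\[
J_z\phi(a)=\sqrt{\Lambda(z)}\int_0^\infty\phi(y)\,\Prob[\mathrm{Poi}(\Lambda(z)y)=a]\,dy .
\]
By Cauchy--Schwarz,
\begin{equation}\label{eq:J}
J_z\phi(a)^2\le\int_0^\infty\phi(y)^2\,\Prob[\mathrm{Poi}(\Lambda(z)y)=a]\,dy,
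\end{equation}
so $J_z:L^2\to\ell^2$ is a contraction. The next lemma is a form of the classical link between birth--death processes and the Feller diffusion.

\begin{lemma}[Single channel: expectations]\label{lem:transport}
For all $\phi\in L^2(\R_+)$,
\[
\E\bigl[\ip{J_{z'}\phi}{\sigma_{z'}}\mid\sigma_z\bigr]=e^{-t}\ip{J_ze^{-\gamma(z,z')\cL}\phi}{\sigma_z}.
\]
\end{lemma}

\begin{proof}
By density we may take $\phi(y)=e^{-\xi y}$ with $\xi>0$. Write $\Lambda'=\Lambda(z')$ and $\gamma=\gamma(z,z')$. Then $J_{z'}\phi(a)=\sqrt{\Lambda'}(\Lambda'+\xi)^{-1}(1-\kappa)^a$ with $\kappa=\xi/(\Lambda'+\xi)$. Only intact sites contribute to the expectation. If the site in position $a$ is intact, its new position is the variable $X$ of Lemma~\ref{lem:count}, and
\[
\E J_{z'}\phi(X)=\frac{\sqrt{\Lambda'}}{\Lambda'+(1+\nu)\xi}\Bigl(1-\frac{M\xi}{\Lambda'+(1+\nu)\xi}\Bigr)^a .
\]
On the other hand, $e^{-\gamma\cL}\phi(y)=(1+\gamma\xi)^{-1}e^{-\xi y/(1+\gamma\xi)}$. Applying $J_z$ and using $\Lambda'\gamma+M=1+\nu$ gives $\sqrt M$ times the displayed expression. Now use \eqref{eq:intact}.
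\end{proof}

We invert the heat flow up to frequency about $m$, a multiple of $8$, with the filter
\[
F_u(\omega)=e^{u\omega}\chi(\omega),\qquad \chi(\omega)=\Prob\bigl[\mathrm{Poi}(\omega/(8m))\le m/8\bigr].
\]

\begin{lemma}[Filter]\label{lem:filter}
Let $u\le1/(32m)$.
\begin{enumerate}
\item[(a)] $0\le F_u(\omega)\le\exp(2m^2\max(u,0))$ for all $\omega\ge0$.
\item[(b)] If $u\le m^{-2}$ and $\omega\le m^2/2$, then $|F_u(\omega)-1|\le Cm^2|u|+e^{-cm}$.
\item[(c)] If $u\ge0$, $\Lambda(z)\ge m$ and $\phi$ is supported in $[0,1]$, then the restriction of $J_zF_u(\cL)\phi$ to positions $a\ge8\Lambda(z)$ has norm at most $Ce^{-m/2}\|\phi\|$.
\item[(d)] For an interval $I\subset[0,1]$, the spectral projection of $\one_I$ onto $\{\cL>m^2/2\}$ has squared norm at most $C/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\alpha=1/(8m)$ and $q=m/8=\alpha m^2$. Markov's inequality gives $\chi(\omega)\le\min(1,2^qe^{-\alpha\omega/2})$. Part (a) follows by treating $\omega\le2m^2$ and $\omega>2m^2$ separately. Part (b) is a Poisson tail bound.

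For (c), Cauchy's formula gives
\[
F_u(\omega)=\frac1{2\pi i}\oint_{|\zeta|=1/4}\frac{e^{-(\alpha-u-\alpha\zeta)\omega}}{\zeta^{q+1}(1-\zeta)}\,d\zeta .
\]
The complex time $s=\alpha-u-\alpha\zeta$ satisfies $\operatorname{Re}s\ge\alpha/2$ and $|s|\le5\alpha/4$. So the planar heat kernel at time $s$ has modulus at most $(2\pi\alpha)^{-1}e^{-|x|^2/(16\alpha)}$, which has mass $8e^{-2m}$ outside $|x|\le2$. Hence $F_u(\cL)\phi$ has norm at most $C4^qe^{-2m}\|\phi\|$ on $y\ge4$. By (a), its full norm is at most $e^{m/16}\|\phi\|$. Sum \eqref{eq:J} over $a\ge8\Lambda(z)$ and use $\Prob[\mathrm{Poi}(4\Lambda(z))\ge8\Lambda(z)]\le e^{-3m/2}$.

For (d), let $\psi$ equal $1$ on $I$ and fall linearly to $0$ over a distance $1/m$. Then $\|\psi-\one_I\|^2\le2/m$, and the Dirichlet form $\int y\psi'^2$ is at most $Cm$. So the projection of $\psi$ has squared norm at most $C/m$.
\end{proof}

\subsection{Hypercontractivity}

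Norms below are taken under the uniform measure, and $\Ent G=\E[G\log G]-\E G\log\E G$. On a cube $\{\pm1\}^K$, let $\E_i$ and $\Ent_i$ act on coordinate $i$ alone. We use the tensorization inequality $\Ent G\le\sum_i\E\Ent_iG$; see \cite[Chapter~4]{BLM}. If $G$ takes the values $1\pm x$ with equal probability, a comparison of power series gives
\begin{equation}\label{eq:twopoint}
x^2/2\le\Ent G\le1-\sqrt{1-x^2}.
\end{equation}

\begin{lemma}[Single channel: hypercontractivity]\label{lem:hyper}
There is an absolute constant $p_0$ such that, for all $q\ge p_0$ and $F\ge0$,
\[
\bigl\|\E[F(\sigma_{z'})\mid\sigma_z]\bigr\|_p\le\|F\|_q,\qquad p=p_0+(q-p_0)e^{2t}.
\]
Moreover, on an edge with $\lambda=\mu$, the process on infinite sequences is reversible.
\end{lemma}

\begin{proof}
\textit{Two points.} Let $G=1\pm x$ and $u=1/p$. We claim that, for an absolute $p_0$ and all $p\ge p_0$,
\begin{equation}\label{eq:two}
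(p-1)\bigl(1-\|G\|_{1-u}\bigr)\ge(1-p_0u)\Ent G,\qquad
1-\|G\|_u\ge(1-p_0u)\Ent G .
\end{equation}
Taylor's formula in $u$ gives $\|G\|_{1-u}\le\E G^{1-u}\le1-u\Ent G+Cu^2x^2$. With \eqref{eq:twopoint}, this proves the first inequality. For $|x|\le0.99$,
\[
\|G\|_u=\sqrt{1-x^2}\,\cosh(u\operatorname{artanh}x)^{1/u}\le\sqrt{1-x^2}+Cux^2,
\]
and the second inequality follows from \eqref{eq:twopoint}. For larger $|x|$, monotonicity in $|x|$ gives $\|G\|_u\le0.15+Cu\le1-\ln2\le1-\Ent G$.

\textit{A finite chain.} It suffices to treat one edge. Consider sequences of fixed length $K$, where an insertion drops the last letter and a deletion appends a uniform one. Let $\pi_i$ move coordinate $i$ to the end. Deletion and insertion at $i$ are the mutually adjoint operators $\mathsf D_iF=\E_i(F\circ\pi_i)$ and $\mathsf I_iF=(\E_iF)\circ\pi_i^{-1}$. The generator is
\[
\mathcal G=\sum_i\bigl[\mu(\mathsf D_i-1)+\lambda(\mathsf I_i-1)+2\eta(\E_i-1)\bigr].
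\]
It preserves the uniform measure and is self-adjoint if $\lambda=\mu$. For $F>0$ and $G=F^p$, set
\[
a_i=(p-1)\,\E\bigl[G-(\E_iF^{p-1})^{p/(p-1)}\bigr],\qquad b_i=\E\bigl[G-(\E_iF)^p\bigr].
\]
Apply Young's inequality $pxy\le(p-1)x^{p/(p-1)}+y^p$ to the three expectations
\[
\E[(\E_iF^{p-1})(F\circ\pi_i)],\qquad \E[(F^{p-1}\circ\pi_i)(\E_iF)],\qquad \E[(\E_iF^{p-1})(\E_iF)].
\]
It shows that $p\,\E[F^{p-1}(\mathsf O-1)F]$ is at most $-a_i$, $-b_i$ and $-a_i-b_i$ for $\mathsf O=\mathsf D_i$, $\mathsf I_i$ and $\E_i$, respectively. By \eqref{eq:two} and homogeneity, both $a_i$ and $b_i$ are at least $(1-p_0/p)\E\Ent_iG$. Since $\lambda+\mu+4\eta=2$, tensorization gives
\[
p\,\E[F^{p-1}\mathcal GF]\le-2(1-p_0/p)\Ent G .
\]
Now let $F_t=e^{t\mathcal G}F$, $p=p_0+(q-p_0)e^{2t}$ and $G=F_t^p$. Then $p'=2(p-p_0)$, so
\[
\frac d{dt}\log\|F_t\|_p=\frac{p'\Ent G+p^2\,\E[F_t^{p-1}\mathcal GF_t]}{p^2\,\E G}\le0 .
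\]

\textit{The limit.} Couple the finite and infinite processes by using the same clocks and letters in the first $K$ positions. They agree on a prefix whose length dominates a $\mathrm{Bin}(K,e^{-\mu t})$ variable. Letting $K\to\infty$ proves both assertions for functions of finitely many coordinates, and hence in general.
\end{proof}

\section{Distance computation}\label{sec:distance}

In this section we assume either the molecular clock or the \emph{symmetric case}, in which $\lambda_e=\mu_e$ for all $e$. In both cases the scale has a common value $\Lambda$ at the leaves. In the symmetric case, reversibility lets us move the root without changing the joint law of the infinite sequences.

Put $g'=(g+g^*)/2$ and fix constants $R,D\ge1$. The constants $C$, $c$ and those in $O(\cdot)$ may depend on $g,R,D$. We then take a small enough power of two $\eps$, and a power of two $N$ that is large enough in terms of $\eps$. Eventually $N$ will be of order $\log n$. Set
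\begin{equation}\label{eq:param}
2^{r_0}=N,\quad L=\eps^{-2}N,\quad 2^r=\eps^{-5}N,\quad m=\eps^{-6}N,\quad\text{and assume}\quad\Lambda_*\ge\eps^{-14}N(N+H).
\end{equation}
An event is \emph{very likely} if it fails with probability at most $e^{-DN}$. All results hold for every $D$. We may therefore take union bounds over $e^{C'N}$ very likely events, as long as $C'$ does not depend on $D$.

\subsection{The estimator}

\head{Probes.}
A \emph{probe} is a rooted binary tree $A$ drawn in $T$. Its leaves are leaves of $T$, and its edges are nonoverlapping paths of length at most $2$. Write $d(z)$ for the number of edges from the root of $A$ to a vertex $z$, and $t(z)$ for the distance. We require
\begin{equation}\label{eq:KS}
t(z)\le g'd(z)+1 .
\end{equation}
Under the clock, probes are directed away from the root of $T$. The \emph{span} of $A$ is the set of points of $T$ that it covers. Two probes are \emph{facing} if their spans are disjoint and the shortest path between the spans joins the two roots.

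Let $\Psi(z)=2^{-d(z)}$. The \emph{front} $W$ consists of the vertices of depth $r$ and the leaves of smaller depth, so that $\sum_{w\in W}\Psi(w)=1$. Each leaf $x$ lies at or below a unique $w(x)\in W$, and comes with a number $\hg_x\in[0,1/(32m)]$. The probe is \emph{calibrated} if, for every $w\in W$,
\begin{equation}\label{eq:calib}
\max_{x:\,w(x)=w}\bigl(\hg_x-\gamma(w,x)\bigr)\le\frac{\eps}{m^2},\qquad
\sum_{x:\,w(x)=w}\frac{\Psi(x)}{\Psi(w)}\bigl|\hg_x-\gamma(w,x)\bigr|\le\frac{\eps}{m^2}.
\end{equation}

\head{Warps.}
For $0\le j\le r_0$, let $q_j=2^{\lceil3(r_0-j)/4\rceil}$ and $\zeta_j=2^{-(r_0-j)/8}/m$. A \emph{warp} assigns to each vertex $z$ of depth $j\le r_0$ a function $s_z:[0,1)\to\zeta_j\Z$. It must be constant on each of $q_j$ equal intervals and vanish on the first. The absolute jumps of all the functions at depth $j$ must sum to at most $2^{j+1}q_j\zeta_j$.

At depth $j$ we are thus choosing an integer vector with at most $2^jq_j$ coordinates and $\ell^1$-norm at most $2\cdot2^jq_j$. Since $\sum_j2^jq_j=O(N)$, there are $e^{O(N)}$ warps, with an absolute constant in the exponent.

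For $w\in W$, let $S_w$ be the sum of the $s_z$ over the vertices of depth at most $r_0$ on the path from the root to $w$. The \emph{blocks} of $w$ are
\[
I_{w,i}=\Bigl[\frac{i-1+\eps}{L},\frac{i-\eps}{L}\Bigr)+S_w\Bigl(\frac{i-1}L\Bigr),\qquad 1\le i\le L .
\]
A block that meets another block, or is not contained in $[0,1)$, is \emph{discarded}, that is, replaced by the empty set. The functions $\phi_{w,i}=\sqrt L\,\one_{I_{w,i}}$ are then orthogonal and have norm at most $1$.

\head{The statistic.}
For a probe $A$ with a warp, define $Y\in\R^L$ by
\begin{equation}\label{eq:Y}
Y(i)=\sum_x\Psi(x)e^{t(x)}\sum_{a<8\Lambda}\bigl(J_xF_{\hg_x}(\cL)\phi_{w(x),i}\bigr)(a)\,\sigma_x(a).
\end{equation}
For two probes, with primes marking the objects attached to $A'$, let
\[
\hC(A,A')=\max\frac1L\ip{Y}{Y'},
\]
where the maximum is over all pairs of warps.

For $N=O(\log n)$ there are polynomially many warps. Also, $F_u(\cL)$ is a planar convolution with a Gaussian times a polynomial of degree $O(m)$. So the coefficients in \eqref{eq:Y} can be computed by quadrature to any inverse polynomial accuracy in polynomial time. We ignore this rounding.

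\begin{proposition}[Estimation guarantee]\label{prop:est}
Let $A,A'$ be calibrated probes whose spans are at distance $\theta>0$. Under the clock, assume that their roots span disjoint subtrees of $T$, so that the probes are facing. The following are very likely.
\begin{enumerate}
\item[(a)] $\hC(A,A')\le100e^{-\theta}+O(\eps)$.
\item[(b)] If the probes are facing, then $\hC(A,A')\le e^{-\theta}+O(\eps)$.
\item[(c)] If they are facing and $\theta\le R$, then $\hC(A,A')\ge e^{-\theta}-O(\eps)$.
\end{enumerate}
\end{proposition}

The rest of the section proves this proposition.

\subsection{Reduction to the front}

Here we consider one probe. In the symmetric case we root the process at the root of the probe. Put $\varrho=e^{2g'}/2$, and note that $\varrho<1$.

\begin{lemma}[Moment bounds on a probe]\label{lem:tree}
There are exponents $1\le p_z\le Ce^{-2t(z)}/\Psi(z)$ with the following property. If no vertex of the set $V$ is an ancestor of another, and $F_z\ge0$, then
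\begin{equation}\label{eq:BL}
\E\prod_{z\in V}F_z(\sigma_z)\le\prod_{z\in V}\|F_z\|_{p_z}.
\end{equation}
Let $S=\sum_{z\in V}\Psi(z)e^{t(z)}E_z\sigma_z$, where the operators $E_z:\ell^2\to\R^L$ have norm $O(1)$ and squared Hilbert--Schmidt norm at most $Q$. Then
\begin{equation}\label{eq:subg}
\E e^{\ip\xi S}\le e^{C|\xi|^2}\quad(\xi\in\R^L),\qquad \E e^{s|S|^2}\le e^{CsQ}\quad(0\le s\le c).
\end{equation}
In particular $|S|^2\le C(Q+N)$ is very likely.
\end{lemma}

\begin{proof}
Give the root the exponent $p_0$. For a child $z'$ of $z$, define $p_{z'}$ by $2p_z=p_0+(p_{z'}-p_0)e^{2\tau(z,z')}$. The two subtrees below $z$ are independent given $\sigma_z$. So \eqref{eq:BL} follows by induction from $\|FF'\|_{p}\le\|F\|_{2p}\|F'\|_{2p}$ and Lemma~\ref{lem:hyper}. With $\kappa_z=e^{-2t(z)}/\Psi(z)$, the recursion reads
\[
\frac{p_{z'}-p_0}{\kappa_{z'}}=\frac{p_z-p_0}{\kappa_z}+\frac{p_0}{2\kappa_z}.
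\]
By \eqref{eq:KS}, $1/\kappa_z\le e^2\varrho^{d(z)}$. Summing along a path gives $p_z\le C\kappa_z$.

For independent uniform signs, $\|e^{\ip b\sigma}\|_p\le e^{p\|b\|^2/2}$. Hence $\log\E e^{\ip\xi S}\le\ip\xi{\Sigma\xi}$, where $\Sigma=C\sum_{z\in V}\Psi(z)E_zE_z^*$. This matrix has norm $O(1)$ and trace $O(Q)$, which gives the first bound in \eqref{eq:subg}. For the second, take $\xi=\sqrt{2s}\,G$ with $G$ a standard Gaussian vector, and average over $G$.
\end{proof}

Let $T_w$ compute normalized block sums of the hidden sequence at $w$, and let $Z$ be their weighted average:
\[
(T_w\sigma)(i)=\sqrt{\frac L{\Lambda(w)}}\sum_{a\in\Lambda(w)I_{w,i}}\sigma(a),\qquad
Z=\sum_{w\in W}\Psi(w)e^{t(w)}T_w\sigma_w .
\]
Since $\|T_w\|^2\le2$, the vector $Z$ satisfies \eqref{eq:subg} with $Q=2L$.

\begin{lemma}[Deconvolution]\label{lem:deconv}
For a calibrated probe and a fixed warp, it is very likely that $|Z|\le C\sqrt L$ and $|Y-Z|\le C\eps\sqrt L$.
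\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:tree}. For $z$ at or below $w\in W$, let $U_z$ have rows $J_zF^z(\cL)\phi_{w,i}$, where
\[
F^z=\sum_{x\text{ below }z}\frac{\Psi(x)}{\Psi(z)}F_{\hg_x-\gamma(z,x)} ,
\]
and put $M_z=\Psi(z)e^{t(z)}U_z\sigma_z$. By Lemma~\ref{lem:transport}, $M_z$ is the conditional expectation given $\sigma_z$ of the sum of $M_x$ over the leaves $x$ below $z$. We compare $Y$, $\sum_xM_x$, $\sum_{w\in W}M_w$ and $Z$.

\textit{Truncation.} The vectors $Y$ and $\sum_xM_x$ differ by the terms with $a\ge8\Lambda$. By Lemma~\ref{lem:filter}(c), we can apply Lemma~\ref{lem:tree} to the leaves with $Q=O(1)$. The difference is very likely $O(\sqrt N)=O(\eps\sqrt L)$.

\textit{The front.} By \eqref{eq:calib} and Lemma~\ref{lem:filter}(a,b), the function $F^w$ is bounded, and $|F^w-1|\le C\eps$ on $[0,m^2/2]$. Part (d) then gives
\[
\|(F^w(\cL)-1)\phi_{w,i}\|^2\le C\eps^2+CL/m\le C\eps^2 .
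\]
For $0\le y\le\Lambda(w)$ we have
\[
\sum_a\bigl|\Prob[\mathrm{Poi}(y)>a]-\one_{a<y}\bigr|\le\sqrt{\Lambda(w)}+1 .
\]
Applied to the two endpoints of a block, this shows that the squared distance from $J_w\phi_{w,i}$ to row $i$ of $T_w$ is at most $CL/\sqrt{\Lambda_*}\le\eps^2$. So Lemma~\ref{lem:tree} applies to $E_w=U_w-T_w$ with $Q=C\eps^2L$. It is very likely that $|\sum_wM_w-Z|\le C\eps\sqrt L$.

\textit{Below the front.} Write $\sum_xM_x-\sum_wM_w=\sum_{j\ge1}\Xi_j$, where
\[
\Xi_j=\sum_{d(z)=r+j}\bigl(M_z-\E[M_z\mid\sigma_{z^-}]\bigr)
\]
and $z^-$ is the parent of $z$. At depth $r+j$ we have $\hg_x-\gamma(z,x)\le\eps/m^2+4j/\Lambda_*$. So $\|U_z\|\le e^{3\eps j}$ by Lemma~\ref{lem:filter}(a).

Fix a unit vector $\xi$ and write $\ip\xi{M_z}=\ip{b_z}{\sigma_z}$. Then
\[
p_z\|b_z\|^2\le C2^{-r-j}e^{6\eps j},\qquad \sum_{d(z)=r+j}\|b_z\|^2\le C\varrho^{r+j}e^{6\eps j}.
\]
The $M_z$ are independent given the sequences at depth $r+j-1$. Symmetrizing with independent signs, and then using \eqref{eq:BL}, we get
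\[
\E e^{s\ip\xi{\Xi_j}}\le\E\exp\Bigl(2s^2\sum_z\ip{b_z}{\sigma_z}^2\Bigr)\le\exp\bigl(Cs^2\varrho^{r+j}e^{6\eps j}\bigr),
\]
provided that $s^2\le c2^{r+j}e^{-6\eps j}$. Here we used $\|e^{u\ip b\sigma^2}\|_p\le e^{2u\|b\|^2}$, valid for $pu\|b\|^2\le1/4$.

Take $s=8j^3\sqrt L/\eps$. This is allowed because $s^2=64\eps j^62^r$ and $\eps$ is small. As $\varrho e^{6\eps}<1$ and $\varrho^r\to0$ when $N\to\infty$, the last exponent is at most $jL$. Hence
\[
\Prob\bigl[\ip\xi{\Xi_j}>\eps\sqrt L/j^2\bigr]\le e^{-7jL}.
\]
A $1/2$-net of the unit sphere with at most $5^L$ points gives $\Prob[|\Xi_j|>2\eps\sqrt L/j^2]\le e^{-5jL}$. Sum over $j$.
\end{proof}

\subsection{Concentration}

Now let $A,A'$ be as in Proposition~\ref{prop:est}. Under the clock, let $\rho$ be the most recent common ancestor of their roots. In the symmetric case, let $\rho$ be the midpoint of the path between their spans, and root the process there.

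For $w\in W$ and $w'\in W'$, let $\mathcal N_{ww'}$ count the sites of $\rho$ that reach both $w$ and $w'$ intact and land in blocks with the same index. A site in position $a$ at $w$ \emph{lands} in block $i$ if $a\in\Lambda(w)I_{w,i}$.

\begin{lemma}[Concentration of the correlation]\label{lem:conc}
For fixed warps, it is very likely that
\begin{equation}\label{eq:mean}
\frac1L\ip Z{Z'}=\sum_{w,w'}\Psi(w)\Psi(w')e^{t(w)+t(w')}\frac{\mathcal N_{ww'}}{\sqrt{\Lambda(w)\Lambda(w')}}+O(\eps).
\end{equation}
\end{lemma}

\begin{proof}
Condition on the \emph{history}, that is, on the times and positions of all insertions, deletions and refreshes. Every letter is then a copy of one of a family of independent uniform signs $\xi_l$, and $\ip Z{Z'}=\sum_{l,l'}a_{ll'}\xi_l\xi_{l'}$. The diagonal terms add up to $L$ times the sum in \eqref{eq:mean}.

Let $\Omega$ be the off-diagonal part. The decoupling inequality \cite[Theorem~6.1.1 and Remark~6.1.3]{Ver} states that
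\[
\E\Phi(\Omega)\le\E\Phi\Bigl(4\sum_{l,l'}a_{ll'}\xi_l\tilde\xi_{l'}\Bigr)
\]
for convex $\Phi$, where $\tilde\xi$ is an independent copy of $\xi$. The sum on the right is $\ip Z{\tilde Z'}$, where $\tilde Z'$ is $Z'$ computed from $\tilde\xi$.

Given the history, the law of $Z$ depends only on the part of the history on $A$'s side of $\rho$, and similarly for $\tilde Z'$. These two parts are independent. So, after averaging over the history, $Z$ and $\tilde Z'$ are independent and have the laws of $Z$ and $Z'$. The two bounds in \eqref{eq:subg} now give
\[
\E e^{\pm\eps\Omega}\le\E e^{C\eps^2|\tilde Z'|^2}\le e^{C\eps^2L}=e^{CN}.
\]
Thus $|\Omega|\le CN/\eps=C\eps L$ is very likely.
\end{proof}

\subsection{Alignment}

For a point $z$ below $\rho$, let $X_z(y)$ be $1/\Lambda(z)$ times the number of sites at $z$ descended from the left end and the first $\lfloor y\Lambda(\rho)\rfloor$ sites of $\rho$. By \eqref{eq:bern} and \eqref{eq:param}, it is very likely that
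\begin{equation}\label{eq:ends}
X_w(1)\le1+\eps\quad\text{and}\quad X_w(1+\eps)\ge1\qquad\text{for all }w\in W\cup W'.
\end{equation}
The $i$th \emph{core} is the set of sites of $\rho$ that are among the first $\lfloor(i-2\eps)\Lambda(\rho)/L\rfloor$ but not among the first $\lfloor(i-1+2\eps)\Lambda(\rho)/L\rfloor$. Given a warp, call $i$ \emph{good for $w$} if every site of the $i$th core that survives to $w$ lands in block $i$.

\begin{lemma}[Existence of a good warp]\label{lem:warp}
In the setting of Proposition~\ref{prop:est}(c), it is very likely that $A$ has a warp for which
\[
\sum_{w\in W}\Psi(w)\,\#\{i:\ i\text{ is not good for }w\}\le C\eps L .
\]
\end{lemma}

\begin{proof}
Regard $\rho$ as the parent of the root of $A$, and put $\Delta_z=X_z-X_{z^-}$. For $r_0<j\le r$, set $q_j=1$ and $\zeta_j=1/m$. Let $z$ have depth $j\le r$, and let $I$ be one of the $q_j$ equal subintervals of $[0,1]$. Let $a_{z,I}$ be the value of $\Delta_z$ at the left endpoint of $I$, except that $a_{z,I}=0$ for the first interval. Define the oscillation
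\[
O_{z,I}=\sup_{y\in\bar I}|\Delta_z(y)-a_{z,I}| .
\]

It is very likely that $X_{z^-}$ increases by at most $2/q_j$ across $I$, for all such $z$ and $I$. (For the first interval, the increase includes the descendants of the left end.) Indeed, by \eqref{eq:bern}, each failure has probability at most $\exp(-c\Lambda_*/(q_jr))$, and $q_j\le2N^{3/4}$.

Condition on the history down to depth $j-1$, and suppose that these bounds hold at that depth. The variables $O_{z,I}$ at depth $j$ are then independent. Each is the maximum of a centered random walk indexed by at most $2\Lambda(z^-)/q_j$ sites of $z^-$. For the first interval the walk starts from the contribution of the left end. By \eqref{eq:bern} and Doob's inequality, $\E\exp(c\sqrt{q_j\Lambda_*}\,O_{z,I})\le C$. So it is very likely that, for all $j\le r$,
\begin{equation}\label{eq:osc}
\sum_{d(z)=j}\sum_IO_{z,I}\le\frac{C(2^jq_j+N)}{\sqrt{q_j\Lambda_*}}\le2^jq_j\zeta_j .
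\end{equation}
The last step uses $\sqrt{\Lambda_*}\ge m/\eps$ and, for $j\le r_0$, the bound $(1+N/(2^jq_j))q_j^{-1/2}\le2\cdot2^{-(r_0-j)/8}$.

For $d(z)=j\le r_0$, let $s_z$ on $I$ be the multiple of $\zeta_j$ nearest to $a_{z,I}$. The jump at the right end of $I$ is at most $O_{z,I}+\zeta_j$. By \eqref{eq:osc}, this defines a warp. Let
\[
\mathrm{err}(w,i)=\sup_{(i-1)/L\le y\le i/L}\Bigl|X_w(y)-y-S_w\Bigl(\frac{i-1}L\Bigr)\Bigr| .
\]
This is at most $1/\Lambda_*$ plus the sum of $O_{z,I}+\zeta_{d(z)}$ over the vertices $z$ from the root to $w$, where $I$ is the interval containing $(i-1)/L$. Choose $w$ according to $\Psi$ and $i$ uniformly. By \eqref{eq:osc}, the mean of $\mathrm{err}(w,i)$ is at most
\[
\frac1{\Lambda_*}+2\sum_{j\le r}\zeta_j\le\frac{C\log(1/\eps)}m\le\frac{\eps^2}L .
\]
Call $(w,i)$ \emph{accurate} if $\mathrm{err}(w,i)\le\eps/L$. All but an $\eps$ fraction of the pairs are accurate.

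If $(w,i)$ is accurate, then $i$ is good for $w$ unless its block is discarded. Moreover, before discarding, that block lies in $[X_w((i-1)/L),X_w(i/L))$. So accurate blocks are pairwise disjoint. All blocks have the same length, so each inaccurate block meets at most two accurate ones. By \eqref{eq:ends}, at most $3\eps L$ accurate blocks of $w$ are not contained in $[0,1)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:est}]
By Lemmas~\ref{lem:deconv} and \ref{lem:conc} and a union bound, it is very likely that $\ip Y{Y'}/L$ is within $O(\eps)$ of the sum in \eqref{eq:mean} for all pairs of warps. It remains to estimate that sum.

Sites of $\rho$ reach both $w$ and $w'$ intact independently, with a probability $\pi_{ww'}$ which by \eqref{eq:intact} satisfies
\[
\Lambda(\rho)\pi_{ww'}=\sqrt{\Lambda(w)\Lambda(w')}\,e^{-\tau(w,w')} .
\]

\textit{Upper bounds.} By \eqref{eq:ends}, only the first $(1+\eps)\Lambda(\rho)$ sites of $\rho$ can land in a block. By Chernoff's bound, it is very likely that $\mathcal N_{ww'}\le(1+3\eps)\Lambda(\rho)\pi_{ww'}+CN/\eps$ for all $w,w'$ and all warps. By \eqref{eq:KS}, $e^{t(w)+t(w')}\le C2^r$. So the second term contributes at most $C2^rN/(\eps\Lambda_*)=O(\eps)$ to \eqref{eq:mean}. The first contributes at most
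\[
(1+3\eps)\,e^{-\theta}\,G\,G',\qquad G=\sum_{w\in W}\Psi(w)e^{t(w)-\tau(w,a)},
\]
where $a$ is the point of the span of $A$ nearest to $A'$, and $G'$ is defined in the same way.

If $a$ is the root of $A$, then $G=1$, which gives (b). In general, let $a^+$ be the first vertex of $A$ at or below $a$. Group the $w$ by their last common ancestor $z$ with $a^+$. Such a group has $\Psi$-mass at most $\Psi(z)$, and its members satisfy $t(w)-\tau(w,a)\le t(z)$. Thus $G\le\sum_{d\ge0}2^{-d}e^{g'd+1}<10$, which gives (a).

\textit{Lower bound.} Now $\tau(w,w')=t(w)+\theta+t(w')$ and $\theta\le R$. Hence $\Lambda(\rho)\pi_{ww'}\ge c2^{-r}\Lambda_*\ge c\eps^{-9}N$. For $\mathcal S\subset\{1,\dots,L\}$, consider the sites in the cores indexed by $\mathcal S$. By Chernoff's bound, at least
\[
(|\mathcal S|/L-6\eps)\,\Lambda(\rho)\pi_{ww'}
\]
of them reach both $w$ and $w'$ intact, except with probability $\exp(-c\eps^{-7}N)$. So it is very likely that this holds for all $w,w'$ and all $2^L$ sets $\mathcal S$ at once. Take the warps of Lemma~\ref{lem:warp} for $A$ and $A'$, and let $\mathcal S$ be the set of indices that are good for both $w$ and $w'$. The sum in \eqref{eq:mean} is then at least $(1-C\eps)e^{-\theta}$.
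\end{proof}

\section{Putting it all together}\label{sec:together}

\head{Choosing the scale.}
Let $N$ be the least power of two exceeding both $(\beta+10)\ln n$ and a large constant. Let $\Lambda$ be the largest power of two with $8\Lambda\le K_x$ for all leaves $x$. Then \eqref{eq:Y} uses observed letters only.

Suppose that $k_*\ge32\eps^{-14}N(N+H)$. By \eqref{eq:bern}, it is very likely that $k_z/2\le K_z\le2k_z$ for all vertices $z$. On that event $\Lambda$ takes one of at most three values, \eqref{eq:param} holds, and $2\le K_z/\Lambda(z)\le64$. We include these values of $\Lambda$ in our union bounds.

Assume now the molecular clock. Some leaf is within $\log_2n$ edges of the root, so $H\le g\log_2n\le N$. The condition on $k_*$ is therefore that of Theorem~\ref{thm:main}. Let $h_z$ be the distance from $z$ down to the leaves, and write $\gamma_z$ for the common value of $\gamma(z,x)$ over the leaves $x$ below $z$. A \emph{clade} is the subtree below a vertex.

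\head{Estimating the blur.}
The parameter $\gamma_z$ can be read from the spread of the leaf lengths. Choose a leaf $x$ below $z$ by a fair downward random walk in $T$. Let $\bar K_z$ and $V_z$ be the mean and variance of $K_x$ under this choice.

\begin{lemma}[Calibration]\label{lem:calib}
Condition on $K_z$, and suppose that $2\le K_z/\Lambda(z)\le64$. For every $p>0$ there is $C_p$ such that, with probability at least $1-p$,
\[
\Bigl|\frac{V_z}{2\Lambda\bar K_z}-\gamma_z\Bigr|\le\frac{C_p}{\Lambda_*}.
\]
\end{lemma}

\begin{proof}
For $y$ at or below $z$ and a leaf $x$ below $y$, put
\[
Q_y=\E[K_x/\Lambda\mid K_y],\qquad \Gamma_y=\int(\lambda+\mu)/\Lambda,
\]
with the integral along the path from $y$ to $x$. Neither depends on $x$. We have $\Gamma_y\le2N/\Lambda_*$ and $|\Gamma_y-2\gamma_y|\le1/\Lambda_*$. By Lemma~\ref{lem:count} and $\Lambda_*\ge N^2$,
\[
\Var(K_x/\Lambda\mid K_y)=\Gamma_yQ_y+O(1/\Lambda_*),
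\]
where the error term is deterministic. If $y$ is $d$ edges below $z$, then \eqref{eq:bern} gives $\E(Q_y-Q_z)^4\le C(d/\Lambda_*)^2$.

Let $S$ be the average of $(K_x/\Lambda-Q_z)^2$ over the random leaf $x$. Then $\E S=\Gamma_zQ_z+O(1/\Lambda_*)$. For two leaves whose last common ancestor $y$ is $d$ edges below $z$, the covariance of their terms in $S$ is
\[
\Var\bigl((Q_y-Q_z)^2+\Gamma_yQ_y\bigr)\le Cd^2/\Lambda_*^2 .
\]
Two independent random leaves have such an ancestor with probability at most $2^{-d}$. Hence $\Var S\le C/\Lambda_*^2$. In the same way, $\E(\bar K_z/\Lambda-Q_z)^2\le C/\Lambda_*$.

Now $V_z/\Lambda^2=S-(\bar K_z/\Lambda-Q_z)^2$. With probability $1-p$, therefore,
\[
V_z/\Lambda^2=\Gamma_zQ_z+O_p(1/\Lambda_*),\qquad \bar K_z/\Lambda=Q_z+O_p(\Lambda_*^{-1/2}),
\]
where the constants depend on $p$. Divide, using $Q_z\ge2$ and $\Gamma_z\Lambda_*^{-1/2}\le2/\Lambda_*$.
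\end{proof}

\head{Building probes.}
Suppose that we know the clade of $u$, together with nonnegative estimates $\hat h$ of its heights. Assume that they are exact at the leaves and within $\eps_0=(g'-g)/2$ elsewhere. We thin the top of the clade so that its front lies at a nearly constant height.

Let $r_1=\min(r_0,\lfloor\hat h_u/g'\rfloor)$ and $G_0=\{u\}$. For $j<r_1$, each $z\in G_j$ and each child $z'$ of $z$, follow the path from $z'$ to the leaf with the smallest label below it. Put into $G_{j+1}$ the last vertex on this path with $\hat h\ge\hat h_u-(j+1)g'$. By induction $z$ is not a leaf, and $z'$ itself meets the condition. So the construction is well defined, and
\[
\hat h_u-jg'\le\hat h_z<\hat h_u-(j-1)g'\qquad(z\in G_j).
\]
Keep the full clades below $G_{r_1}$. The result is a probe $A_u$, which we call a \emph{skeleton}. Each selection is made among at most $1+2/f$ vertices. So, over all admissible $\hat h$, a clade has at most $e^{C_fN}$ skeletons, with $C_f$ depending only on $f$.

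All leaves of $A_u$ receive the same value $\hg$. If $r_1<r_0$, we take $\hg=0$. The front then has height at most $1$, so $A_u$ is calibrated.

If $r_1=r_0$, we take the median of $V_z/(2\Lambda\bar K_z)$ over the $N$ vertices $z\in G_{r_0}$. We round it down to a multiple of $m^{-3}$ and cap it at $1/(32m)$. For a fixed skeleton, these $N$ ratios are independent given the lengths $K_z$. Half of them violate Lemma~\ref{lem:calib} with probability at most $2^Np^{N/2}$, which is at most $e^{-DN}$ for a small constant $p$. The heights in $G_{r_0}$ differ by at most $1$, and the front lies at most $r-r_0$ edges lower. So it is very likely that
\[
|\hg-\gamma_w|\le\frac{C\log(1/\eps)}{\Lambda_*}+\frac1{m^3}\le\frac{\eps}{m^2}\qquad(w\in W),
\]
and $A_u$ is calibrated.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R=1$. We use a union bound over all pairs of disjoint clades, all their skeletons, and all values of $\hg$ and $\Lambda$. For $D$ large in terms of $f$, the following holds with probability at least $1-n^{-\beta}$. Every skeleton is calibrated by the rule above, and Proposition~\ref{prop:est} holds for every calibrated pair. This event does not depend on the choices made by the algorithm.

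In $A_u$, the weight $e^{t(x)}=e^{h_u}$ is the same for all leaves. By leaving it out of \eqref{eq:Y}, we can compute
\[
c(u,v)=e^{-h_u-h_v}\,\hC(A_u,A_v).
\]
If the last common ancestor of $u$ and $v$ has height $h$, then
\begin{equation}\label{eq:c}
c(u,v)\le e^{-2h}+C\eps e^{-h_u-h_v},\qquad\text{and}\qquad c(u,v)\ge e^{-2h}-C\eps e^{-h_u-h_v}\ \text{ for siblings.}
\end{equation}

The algorithm starts with the $n$ leaves as clusters. At each step it merges the pair maximizing $c(u,v)$ and assigns the height estimate $\max(0,-\frac12\ln c(u,v))$ to the new vertex.

Suppose that the current clusters are clades, with heights known within $\eps_0$. Let $h^*$ be the least height of a vertex not yet constructed. A vertex of that height has two current clusters as children. Every current cluster has height at least $h^*-g$, so the error terms in \eqref{eq:c} are at most $C\eps e^{-2h^*}$. Two current clusters that are not siblings have their last common ancestor at height at least $h^*+f$. For small $\eps$, the maximizing pair is therefore a pair of siblings. By \eqref{eq:c}, the new height is estimated within $O(\eps)\le\eps_0$. The theorem follows by induction.
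\end{proof}

\section{Lower bounds}\label{sec:lower}

Here we use the original finite sequences and the original time units.

\subsection{Extinction}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Call a vertex \emph{blank} if it, its children and its grandchildren all have empty sequences. We first show that a blank vertex exists with probability at least $3/4$.

Given that a vertex has length $K$, the lengths $K_1,K_2$ of its children are independent. As $K\to\infty$, $(K_i-K)/\sqrt K$ has bounded second moment and tends in law to a nondegenerate centered Gaussian. By concavity, there are $K_0$ and $c_0>0$ such that
\[
\E\sqrt{\min(K_1,K_2)}\le\sqrt K+\frac{\E\min(K_1,K_2)-K}{2\sqrt K}\le\sqrt K-c_0\qquad(K>K_0).
\]

Extend the tree downward indefinitely and explore it from the root. At a vertex with $K>K_0$, move to the child with the shorter sequence. At a vertex with $K\le K_0$, stop if its first child is blank, and otherwise move to a fixed descendant three levels down. In the second case we stop with probability at least some $p>0$.

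Define a potential equal to $\sqrt K+C'$ before stopping and to $0$ afterwards. For $C'$ large, it decreases by at least $c_0$ in expectation at every step. So the expected number of steps is at most $(\sqrt k+C')/c_0$. If $k\le c\log^2n$ with $c$ small, Markov's inequality shows that the exploration stops inside the original tree with probability at least $3/4$.

Now label the leaves uniformly at random. A \emph{configuration} is a labeled tree together with sequences at all its vertices. If there is a blank vertex, choose one of least depth, breaking ties by the smallest leaf label below it. Its four grandchildren can be paired in three ways. The three resulting configurations have the same probability, the same leaf sequences and the same chosen vertex, but different topologies. So any procedure fails with probability at least $\frac34\cdot\frac23=\frac12$.
\end{proof}

\begin{remark}[Trees of any height]\label{rem:height}
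Fix rates with $\lambda=\mu>0$, and take any large tree with branch lengths in $[f,g]$. Let $x$ be a leaf at distance $H$ from the root, $y$ its parent and $z$ its grandparent. Exchanging the subtrees at the siblings of $x$ and $y$ gives a different topology, of height at most $H+g$. By \eqref{eq:pgf} with $\kappa=1$, the sequences at $z$, $y$, $x$ and the two siblings are all empty with probability at least $ce^{-Ck/H}/H$. On this event the data have the same law under both trees. Since $H\le gn$, a failure probability of $n^{-2}$ on both requires $k\ge cH\log n$.
\end{remark}

\subsection{Loss of information above the bound}

For a law $P$ on $\{\pm1\}^K$, let $\KL(P)$ be its relative entropy with respect to the uniform law.

\begin{lemma}[One indel: entropy contraction]\label{lem:sdpi}
Deleting a uniformly chosen site from a sequence of length $K$ multiplies $\KL$ by at most $1-1/K$. Inserting a uniform letter in a uniformly chosen position, so as to reach length $K$, multiplies $\KL$ by at most $1-1/(K+1)$.
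\end{lemma}

\begin{proof}
The first claim follows from convexity and Han's inequality \cite[Chapter~4]{BLM}.

For the second, let $P$ be the initial law. Let $G_i$ be the density after an insertion in position $i$, and let $G=K^{-1}\sum_iG_i$. Then $\Ent G_i=\KL(P)$, so
\[
\KL(P)-\Ent G=\frac1K\sum_i\E[G_i\log(G_i/G)].
\]
Let $G^{(i)}=\exp(\E_i\log G)$. The function $G_i$ does not depend on coordinate $i$. Using $a\log(a/b)\ge a-b$ and then \eqref{eq:twopoint},
\[
\E[G_i\log(G_i/G)]=\E[G_i\log(G_i/G^{(i)})]\ge1-\E G^{(i)}=\E[\E_iG-G^{(i)}]\ge\E\Ent_iG .
\]
By tensorization, $\KL(P)-\Ent G\ge(\Ent G)/K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
By (a), we may assume that $k\ge c_1\log^2n$. We compare two trees that differ only in the pairing of the four grandchildren $v_1,\dots,v_4$ of the root. Let $d=\lfloor c_2\log n\rfloor$. We reveal the sequences $d$ levels below the $v_i$, which can only help. We also reveal the whole trajectory of the sequence length on these $d$ levels.

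By \eqref{eq:bern} and Doob's inequality, all these lengths stay in $[k/2,2k]$ except with probability $C2^de^{-ck/d}$. This is $o(1)$ for $c_2$ small. Call the good event $\mathcal E$.

Condition on the revealed lengths. Every sequence is then uniform. Read upward, an insertion is a uniform deletion and a deletion is a uniform insertion. By Lemma~\ref{lem:sdpi}, reversing an event that occurs at length $K$ multiplies $\KL$ by at most $K/(K+1)$. Substitutions over time $s$ multiply it by at most $e^{-4\eta s}$ \cite{AG}. Let $\vartheta_z$ be the product of these factors on the edge above $z$.

Let $I_z$ be the mutual information, given the lengths, between the sequence at $z$ and the revealed sequences below $z$. The two subtrees of $z$ are conditionally independent given its sequence. Applying the contraction to the posterior laws at the children $z',z''$ gives
\[
I_z\le\vartheta_{z'}I_{z'}+\vartheta_{z''}I_{z''}.
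\]
At the bottom level, $I_z\le2k$ on $\mathcal E$.

At length $K$, indels occur at rate $\lambda(2K+1)$. So along a path, the product of the factors $K/(K+1)$ times $\exp\int\lambda\frac{2K+1}{K+1}$ is a nonnegative supermartingale. On $\mathcal E$ the integrand is at least $2\lambda-2\lambda/k$. Summing over the $2^d$ paths,
\[
\E[I_{v_i};\mathcal E]\le2k\bigl(2e^{-2\tau+2\lambda t/k}\bigr)^d .
\]
Since $\tau>g^*$, this is $o(1)$ when $k\le n^c$ with $c$ small.

By Pinsker's inequality, given the lengths, the revealed sequences below $v_i$ are independent of the sequence at $v_i$ up to an average total variation error $o(1)$. Hence the total variation distance between the two trees is at most $o(1)$ plus the distance between the two laws of $(K_{v_1},\dots,K_{v_4})$.

By the local central limit theorem, an edge takes any length in $[k-\sqrt k,k+\sqrt k]$ to any other length in that interval with probability at least $c/\sqrt k$. Summing over the lengths at the two children of the root, both laws give mass at least $c/k^2$ to each quadruple from this interval. There are order $k^2$ such quadruples. So the total variation distance is bounded away from $1$.
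\end{proof}

\section{Extensions}\label{sec:ext}

\subsection{General trees below the bound}

Without a clock, two subtrees can look like siblings while an unexplored part of the tree is attached between them. This difficulty was identified and resolved for substitution models in \cite{DMRa}. We handle it by keeping a pool of candidates.

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Choose $N$ and $\Lambda$ as in Section~\ref{sec:together}. Since $H\ge\Delta\log_2n$, either hypothesis gives \eqref{eq:param}. We use probes whose edge lengths are known and lie in $\Delta\Z\cap[\Delta,g]$.

In case (b), we can set $\hg_x=\gamma(w(x),x)$ exactly. In case (a), we set $\hg_x=0$. The mean depth of a leaf under a fair downward walk is its entropy in bits, which is at most $\log_2n$. So the sum in \eqref{eq:calib} is at most $4(\log_2n)/\Lambda$, and this is at most $\eps/m^2$ when $k\ge C\log^3n$. In both cases all probes are calibrated.

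Let $R\in[9,10]$ be a multiple of $\Delta$. Let $\hat\tau(A,A')$ be the multiple of $\Delta$ nearest to $-\ln\hC(A,A')$ if that multiple is at most $R$, and $\infty$ otherwise (including when $\hC\le0$). Call two probes \emph{near} if their spans are within distance $7$. For small $\eps$, Proposition~\ref{prop:est} gives two facts, each very likely for a fixed pair.
\begin{enumerate}
\item[(i)] For facing probes at distance $\theta$, we have $\hat\tau=\theta$ if $\theta\le R$, and $\hat\tau=\infty$ otherwise.
\item[(ii)] For probes that are not near, $\hat\tau>2g$.
\end{enumerate}

\textit{A test.} Let $A,A'$ have disjoint leaf sets, and let $\theta\in\Delta\Z\cap[2\Delta,2g]$. Write $A_z$ for the subprobe below $z$, and put $\theta_{zz'}=t(z)+\theta+t(z')$. We \emph{accept} $(A,A',\theta)$ if, for all vertices $z$ of $A$ and $z'$ of $A'$, the value $\hat\tau(A_z,A'_{z'})$ equals $\theta_{zz'}$ when $\theta_{zz'}\le R$ and equals $\infty$ otherwise.

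Assume (i) and (ii) for all pairs of subprobes. We claim that the test accepts exactly when $A,A'$ are facing at distance $\theta$. One direction is (i). Conversely, suppose that the test accepts. By (ii), $A$ and $A'$ are near. It is therefore enough to show, by induction on size, that every near pair $B=A_z$, $B'=A'_{z'}$ is facing at distance $\theta_{zz'}$.

If both are single leaves, this follows from (i). Otherwise, let $B_1,B_2$ be the subprobes at the children of $z$, with roots $z_1,z_2$, and call the two edges at $z$ the \emph{top} of $B$. If $B$ is a single leaf, let $B_1=B_2=B$ and let $B$ be its own top. Use the same notation for $B'$.

Let $a,a'$ be closest points of the two spans. Then $a$ lies in the top of $B$. Otherwise it would be a nonroot point of some $B_i$, and the smaller pair $(B_i,B')$ would be near but not facing. Likewise, $a'$ lies in the top of $B'$. So there is a walk from $z_i$ to $z'_j$ through $a$ and $a'$ of length at most $7+4g\le R$.

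Each pair $(B_i,B'_j)$ is facing. If it is near, this holds by induction. If it is not near, the walk meets the span of $B_i$ only at $z_i$. Indeed, its first two parts meet that span only there, and its last part stays within $2g$ of $z_j'$. By symmetry, the walk meets the span of $B_j'$ only at $z_j'$.

By (i) and acceptance, $\tau(z_i,z'_j)=\tau(z_i,z)+\theta_{zz'}+\tau(z',z'_j)$ for all $i,j$. The distances between finitely many points of a tree determine the subtree they span. So the two tops are joined by a path of length $\theta_{zz'}$ from $z$ to $z'$. Hence $B,B'$ are facing at that distance, and the claim is proved.

\textit{The algorithm.} Start with a pool consisting of the $n$ leaves, and run $n$ rounds. In each round, test all triples $(A,A',\theta)$ from the pool. For each accepted triple and each way of writing $\theta=s+s'$ with $s,s'\in\Delta\Z\cap[\Delta,g]$, join $A$ and $A'$ to a new root by edges of lengths $s$ and $s'$. The \emph{type} of the new probe consists of the smallest leaves $x$ of $A$ and $x'$ of $A'$, and the distance from $x$ to the new root. At the end of the round, keep only one probe of each type, with as many leaves as possible, breaking ties by a fixed rule. There are $O(n^3)$ types.

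Consider the ideal run, in which every test is answered correctly. It is deterministic and puts $O(n^4)$ probes in the pool, and their subprobes are among them. With probability at least $1-n^{-\beta}$, facts (i) and (ii) hold for all pairs of these probes. The actual run then coincides with the ideal one.

A type determines the position of the root in $T$ and the two directions in which the probe leaves it. So a clade of $T$ is the unique largest probe of its type, and is never removed. By induction, all clades with at most $j$ levels are in the pool after $j$ rounds. At the end the pool contains a probe with all $n$ leaves, and any such probe has the unrooted topology of $T$.
\end{proof}

\subsection{General trees with arbitrary rates}

With polynomial length, block sums as in \cite{DR} are enough, provided that each leaf is cut in proportion to its own length.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
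Let $L=n^a$ for a large integer $a$. Cut the sequence at each leaf $x$ into $L$ consecutive blocks of nearly equal size, with letter sums $B_{x,i}$. Cut the root sequence in the same way, and let $B^*_{x,i}$ be the sum of the letters at $x$ descended from the $i$th root block.

Put $\vartheta=\sqrt{n/k_*}$, and take $C$ large enough that $\vartheta\le1/L$. Apply Lemma~\ref{lem:count} with the scale $\Lambda(z)=k_z$, noting that paths have length at most $gn$. It shows that $K_x-k_x$, and the differences between the endpoints of the two kinds of block, have $L^2$-norm $O(\vartheta k_x)$. Given the history, the letters at $x$ are independent and centered. Therefore
\[
\E(B_{x,i}-B^*_{x,i})^2=O(\vartheta k_x),\qquad \E B_{x,i}^2=O(k_x/L),\qquad \E(B^*_{x,i})^4=O(k_x^2/L^2).
\]
By Cauchy--Schwarz, $\sum_iB_{x,i}B_{y,i}$ and $\sum_iB^*_{x,i}B^*_{y,i}$ differ in $L^1$ by $O(\sqrt{L\vartheta k_xk_y})$. The second sum has independent terms and variance $O(k_xk_y/L)$. By \eqref{eq:intact}, its mean is $\sqrt{k_xk_y}\,e^{-\tau(x,y)}$.

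Thus, for any fixed $b$, we can choose $a$ and then $C$ so that, with probability at least $1-n^{-\beta}$,
\[
\Bigl|\frac{\sum_iB_{x,i}B_{y,i}}{\sqrt{K_xK_y}}-e^{-\tau(x,y)}\Bigr|\le n^{-b}\qquad\text{for all leaves }x\ne y .
\]
Let $\hat\tau(x,y)$ be minus the logarithm of this ratio, or $\infty$ if the ratio is not positive.

We now use \cite[Theorem~1 and Corollary~1]{DMRb}. Suppose that all edges are longer than $4\alpha$, and that each edge lies on a path of length at most $\ell$ between two leaves. Suppose also that $M_0>2\ell+5\alpha$ and that $|\hat\tau-\tau|<\alpha$ whenever $\min(\hat\tau,\tau)<M_0+\alpha$. Then a polynomial-time algorithm recovers the tree from $\hat\tau$. In a binary tree with edges of length at most $g$ we can take $\ell=O(\log n)$. So these hypotheses hold with $\alpha=f/5$, $M_0=O(\log n)$ and $b$ large.
\end{proof}

\begin{remark}[GTR model]
This proof uses only that letters are bounded and centered, have unit variance, and decorrelate at an exponential rate. Consider the general time-reversible model with rate matrix $\eta_eQ$, where $Q$ is known and has second eigenvalue $-1$, and where new letters are stationary. Replace letters by the entries of the corresponding normalized eigenvector, as in \cite{DR}. Theorem~\ref{thm:poly} then holds with $\tau_e=(\eta_e+(\lambda_e+\mu_e)/2)t_e$.
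\end{remark}

\section{Concluding remarks}

For equal positive indel rates under a molecular clock, the sequence-length requirement is $\Theta(\log^2n)$ below the Kesten--Stigum bound and polynomial above it. We have not treated the critical value itself, and two other questions remain.

First, the lower bound of order $\log^2n$ comes from extinction. We do not know whether $O(\log n)$ sites suffice when no sequence can become short, for instance when $\lambda>\mu$ are fixed. Second, without a clock, Theorem~\ref{thm:sym} needs symmetric rates and discretized lengths. For unknown edge-dependent rates on trees of logarithmic height, it leaves a gap between $\log^2n$ and $\log^3n$. It also does not cover the slightly asymmetric rates or the very short branches allowed in \cite{GZ}. Is $k_*\ge CH\log n$ sufficient on every tree with branch lengths in $[f,g]$ and $g<g^*$?

\begin{thebibliography}{99}\small
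\bibitem{AG} R. Ahlswede and P. G\'acs. Spreading of sets in product spaces and hypercontraction of the Markov operator. \emph{Ann. Probab.} 4 (1976).
\bibitem{ABH} A. Andoni, M. Braverman and A. Hassidim. Phylogenetic reconstruction with insertions and deletions. Manuscript (2010).
\bibitem{ADHR} A. Andoni, C. Daskalakis, A. Hassidim and S. Roch. Global alignment of molecular sequences via ancestral state reconstruction. \emph{Stochastic Process. Appl.} 122 (2012).
\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart. \emph{Concentration Inequalities}. Oxford Univ. Press (2013).
\bibitem{DMRa} C. Daskalakis, E. Mossel and S. Roch. Evolutionary trees and the Ising model on the Bethe lattice: a proof of Steel's conjecture. \emph{Probab. Theory Related Fields} 149 (2011).
\bibitem{DMRb} C. Daskalakis, E. Mossel and S. Roch. Phylogenies without branch bounds: contracting the short, pruning the deep. \emph{SIAM J. Discrete Math.} 25 (2011). arXiv:0801.4190.
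\bibitem{DR} C. Daskalakis and S. Roch. Alignment-free phylogenetic reconstruction: sample complexity via a branching process analysis. \emph{Ann. Appl. Probab.} 23 (2013), 693--721.
\bibitem{ESSW} P. L. Erd\H{o}s, M. A. Steel, L. A. Sz\'ekely and T. J. Warnow. A few logs suffice to build (almost) all trees (I). \emph{Random Structures Algorithms} 14 (1999).
\bibitem{FLR} W.-T. L. Fan, B. Legried and S. Roch. Impossibility of consistent distance estimation from sequence lengths under the TKF91 model. arXiv:2005.11625.
\bibitem{GZ} A. Ganesh and Q. Zhang. Optimal sequence length requirements for phylogenetic tree reconstruction with indels. \emph{Proc. STOC} (2019). arXiv:1811.01121.
\bibitem{Gross} L. Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.} 97 (1975).
\bibitem{HPPZ} N. Holden, R. Pemantle, Y. Peres and A. Zhai. Subpolynomial trace reconstruction for random strings and arbitrary deletion probability. arXiv:1801.04783.
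\bibitem{Kendall} D. G. Kendall. On the generalized ``birth-and-death'' process. \emph{Ann. Math. Statist.} 19 (1948).
\bibitem{MHR} R. Mihaescu, C. Hill and S. Rao. Fast phylogeny reconstruction through learning of ancestral sequences. \emph{Algorithmica} 66 (2013).
\bibitem{Mossel} E. Mossel. Phase transitions in phylogeny. \emph{Trans. Amer. Math. Soc.} 356 (2004).
\bibitem{MP} E. Mossel and Y. Peres. Information flow on trees. \emph{Ann. Appl. Probab.} 13 (2003).
\bibitem{PR} Y. Peres and S. Roch. Reconstruction on trees: exponential moment bounds for linear estimators. \emph{Electron. Commun. Probab.} 16 (2011), 251--261.
\bibitem{Roch} S. Roch. Sequence-length requirement of distance-based phylogeny reconstruction: breaking the polynomial barrier. \emph{Proc. FOCS} (2008). arXiv:0908.2061.
\bibitem{TKF} J. L. Thorne, H. Kishino and J. Felsenstein. An evolutionary model for maximum likelihood alignment of DNA sequences. \emph{J. Mol. Evol.} 33 (1991).
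\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge Univ. Press (2018).
\end{thebibliography}

\end{document}
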